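# Ground states of gapped spin chains in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state of a gapped chain of $n$ quantum spins can be approximated by a matrix product state in polynomial time. Arad, Landau, Vazirani and Vidick raised the possibility that $n^{1+o(1)}$ operations suffice. In this work, we prove that they do, for every gapped chain with nearest-neighbor interactions. The algorithm is a single randomized sweep. Its analysis regards each truncation as the outcome of a preconditioned eigenvalue iteration and measures the error in the geometry of the preconditioner. The same sweep treats chains with polynomially many low-lying eigenvalues in polynomial time, where the previous bound was quasi-polynomial. For a fixed gap and accuracy $\varepsilon$, it produces bond dimension $\exp(\widetilde O(\log^{2/3}(n/\varepsilon)))$, improving the known exponent $3/4$. A chain built from the exclusion process shows that the exponent $2/3$ is optimal.

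## 1 Introduction

Consider the Hamiltonian of a chain of $n\ge2$ sites of dimension $d\ge 2$,
$$H=H_1+\dots+H_{n-1}\quad\text{on }(\mathbb C^d)^{\otimes n},\qquad 0\preceq H_i\preceq I,\tag{1}$$
where $H_i$ acts on sites $i$ and $i+1$. Let $\lambda_1\le\lambda_2\le\cdots$ be its eigenvalues. This work concerns the cost of approximating $\lambda_1$ and its eigenvector $u_*$, the ground state, when $\lambda_2-\lambda_1\ge\Delta$ for some $0<\Delta\le1$. Since $H$ has order $d^n$, the approximation is sought as a matrix product state (MPS), or tensor train. An MPS of bond dimension $D$ is described by at most $ndD^2$ numbers, and each of its $d^i\times d^{n-i}$ unfoldings has rank at most $D$.

The method of choice in practice is DMRG [1]. The cost of one of its sweeps is linear in $n$, but it comes without a general guarantee of success. On the rigorous side, Hastings [2] showed that a polynomial bond dimension is enough. Arad, Kitaev, Landau and Vazirani [3] (see also [7]) lowered this to
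$$\log D=\widetilde O\big(\Delta^{-1}+\Delta^{-1/4}\log^{3/4}(n/\varepsilon)\big)\tag{2}$$
for accuracy $\varepsilon$ and fixed $d$, where $\widetilde O$ hides logarithms of its argument. They obtained the exponent $2/3$ for frustration-free chains, that is, when $\lambda_1=0$.

Finding such an MPS has been much more expensive than storing it. The first polynomial algorithm is due to Landau, Vazirani and Vidick [4], with refinements in [5, 6]. The best general results known to us are those of Arad, Landau, Vazirani and Vidick [7]. Even for frustration-free chains, their bound is $n^{1+o(1)}$ times the cost of multiplying $n\times n$ matrices, and they leave open whether a total cost of $n^{1+o(1)}$ is possible. For chains without a gap, but with only polynomially many eigenvalues within a constant distance of $\lambda_1$, their algorithm takes time $n^{O(\log n)}$. Almost linear time has since been reached for thermal states [8], but only at inverse temperatures $o(\log n)$, which is not enough to isolate the ground state.

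In this work, we answer the question of [7] for all gapped chains (1). Our main result, Theorem 8, yields an MPS of accuracy $\varepsilon$ in $nD^{O(1)}$ operations, with bond dimension at most $D$, where
$$\log D=\widetilde O\big(\Delta^{-1}+\Delta^{-1/3}\log^{2/3}(n/\varepsilon)\big).\tag{3}$$
For a fixed gap and $\varepsilon=n^{-O(1)}$, the cost is $n^{1+o(1)}$. The same theorem replaces the bound $n^{O(\log n)}$ by a polynomial. Theorem 14 shows that the second term in (3) is sharp in $n$, $\varepsilon$ and $\Delta$.

Our starting point is the analysis by Alimisis, Kressner, Shao and Vandereycken [9] of a variant of preconditioned inverse iteration,
$$u_{t+1}=u_t-B^{-1}\big(Au_t-\lambda(u_t)u_t\big),\tag{4}$$
where $\lambda(u)$ is the Rayleigh quotient. The classical theory [10] needs $\lambda(u_0)<\lambda_2$. In [9], one passes to $x=B^{1/2}u$ and follows the angle to $B^{1/2}u_*$ instead. The condition on $u_0$ then concerns only its overlap with the eigenvector, and involves $B$ only through the distortion it causes there. This is the situation we meet when truncating a bond: the starting vector is random and has a large Rayleigh quotient, while the natural preconditioner is badly conditioned but hardly distorts $u_*$. We use this viewpoint of [9], though not its convergence theorem.

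Several other ingredients are borrowed. Maintaining a subspace that supports the left part of $u_*$ goes back to [4]. Improving a random subspace with a Chebyshev filter is from [7], and the pigeonhole and interpolation argument in Proposition 7 is adapted from [3]. Singular value decay was also derived from iterative methods in [11]. Two points distinguish our approach from [3, 4, 7]. The preconditioner replaces the spectral truncation of $H$, which perturbs $u_*$ and is responsible for the exponent $3/4$. Moreover, each filter is built for the already compressed Hamiltonian, so that a finished site is never revisited.

Throughout, $\|\cdot\|$ is the Euclidean or spectral norm, $\|u\|_B^2=u^*Bu$, and identity factors in Kronecker products are often omitted. We write $\lambda_j(A)$ for the $j$th smallest eigenvalue, with $\lambda_j(A)=\infty$ if $j$ exceeds the order of $A$. The letters $C,c$ denote positive absolute constants. Costs are counted in exact arithmetic operations, including square roots, comparisons and random signs.

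## 2 Truncation as preconditioned iteration

Like Wilson's renormalization [12], the algorithm builds nested subspaces from left to right. Set $D_0=1$ and $K_1=0\in\mathbb C^{d\times d}$. For $i=1,\dots,n-1$, choose a matrix $Q_i\in\mathbb C^{dD_{i-1}\times D_i}$ with orthonormal columns and compute
$$K_{i+1}=Q_i^*K_iQ_i\otimes I_d+(Q_i\otimes I_d)^*(I_{D_{i-1}}\otimes H_i)(Q_i\otimes I_d).\tag{5}$$
The matrices $H^{(i)}:=K_i+H_i+\dots+H_{n-1}$ on $\mathbb C^{dD_{i-1}}\otimes(\mathbb C^d)^{\otimes(n-i)}$ satisfy
$$H^{(1)}=H,\qquad H^{(i+1)}=(Q_i\otimes I)^*H^{(i)}(Q_i\otimes I),\qquad H^{(n)}=K_n.$$
Thus $K_n$ is a compression of $H$. A vector $y\in\mathbb C^{dD_{n-1}}$ represents, isometrically, the MPS with cores $Q_1,\dots,Q_{n-1},y$. The task is to choose $Q_i$ with few columns so that the low eigenvectors of $H^{(i)}$ almost lie in the range of $Q_i\otimes I$.

Fix $i$ and an integer $s\ge3$. Let $\mathcal X_0=\mathbb C^N$ with $N=dD_{i-1}$, let $\mathcal X_j$ be the space of site $i+j$ for $0<j<s$, and let $\mathcal X_s$ comprise all remaining sites. Put $\mathcal Y=\mathcal X_1\otimes\dots\otimes\mathcal X_s$ and $h_j=H_{i+j-1}$. Beyond the end of the chain, we use one-dimensional spaces and zero interactions. Up to a multiple of the identity, $H^{(i)}$ equals
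$$A=A_L+h_1+\dots+h_s+A_R,\qquad 0\le\lambda_1(A_L)\le1,\quad\lambda_1(A_R)=0,\tag{6}$$
where $A_L$ is a shifted copy of $K_i$ and $A_R$ acts on $\mathcal X_s$. We can write $h_j=\sum_{\alpha=1}^{d^2}E_{j\alpha}\otimes E'_{j\alpha}$, where the $E_{j\alpha}$ are the matrix units of the last site in $\mathcal X_{j-1}$ (zero if there is no such site).

Until Section 4.4, $u_*$ denotes any unit eigenvector of $A$ whose eigenvalue $\lambda$ satisfies
$$\lambda\le\lambda_1(A)+s-1,\qquad \lambda+\gamma\le\lambda_{r+1}(A),\tag{7}$$
for some $r\ge1$ and $0<\gamma\le1$. We precondition by decoupling the two ends of the chain:
$$B:=A_L+A_R+sI,\qquad V:=B-(A-\lambda I)=(s+\lambda)I-\sum_{j=1}^sh_j.\tag{8}$$
Testing $A$ on a lowest eigenvector of $A_L+A_R$ gives $\lambda_1(A)\le s+1$. Hence $0\le\lambda\le2s$, and
$$B\succeq sI,\qquad 0\preceq V\preceq3sI,\qquad Bu_*=Vu_*.\tag{9}$$

The iteration (4) will only be run in the analysis. We may therefore replace $\lambda(u_t)$ by the exact eigenvalue, as in the ideal method of [13].

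**Proposition 1.** *Let $u_{t+1}=u_t-B^{-1}(A-\lambda I)u_t$. Then $x_t:=B^{1/2}u_t$ satisfies $x_{t+1}=Sx_t$, where $S:=B^{-1/2}VB^{-1/2}$ is positive semidefinite and fixes $x_*:=B^{1/2}u_*$.*

*Proof.* By (8), $u_{t+1}=B^{-1}Vu_t$. The properties of $S$ follow from (9). ∎

## 3 Quality of the preconditioner

The condition number of $B$ may grow linearly with $n$. The two properties that we need are independent of $n$.

### 3.1 Global: number of slow directions

**Lemma 2.** *At most $r$ eigenvalues of $S$ exceed $\tau:=3s/(3s+\gamma)$.*

*Proof.* Let $u$ lie in the span of the eigenvectors of $A$ with index larger than $r$, a subspace of codimension at most $r$. By (7) and (9),
$$u^*Bu=u^*Vu+u^*(A-\lambda I)u\ge u^*Vu+\gamma\|u\|^2\ge\tau^{-1}u^*Vu.$$
The Courant–Fischer theorem gives the claim. ∎

Let $\mathcal S$ be the span of the eigenvectors of $S$ with eigenvalue above $\tau$, and let $\mathcal Z:=B^{-1/2}\mathcal S$. Then $x_*\in\mathcal S$, $u_*\in\mathcal Z$ and $\dim\mathcal Z\le r$.

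### 3.2 Local: distortion at the eigenvector

For a unit eigenvector, the angle of distortion of [9] is given by $\sin\varphi=1/(\|u_*\|_B\|u_*\|_{B^{-1}})$.

**Lemma 3.** *We have $\|u_*\|_B^2\le\|Bu_*\|\le3s$. In particular, $\sin\varphi\ge1/\sqrt3$.*

*Proof.* By (9), $\|Bu_*\|=\|Vu_*\|\le3s$ and $\|u_*\|_{B^{-1}}^2\le1/s$. ∎

As in the experiments of [9], we start from a smoothed vector $u_0=B^{-1}\omega$. By Lemma 3,
$$\frac{|u_*^*Bu_0|}{\|u_*\|_B\|u_0\|_B}\ge\frac1{\sqrt3}\,\frac{|u_*^*\omega|}{\|\omega\|}.$$
The change of geometry thus costs only a constant factor in overlap.

## 4 Convergence analysis

We first show that the accelerated iteration converges from a starting vector of low rank. We then show that its result almost lies in $\mathcal U\otimes\mathcal Y$ for a small subspace $\mathcal U\subset\mathcal X_0$ that can be computed without knowing $\lambda$ or $A_R$.

### 4.1 Contraction

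Let $T_\ell$ be the Chebyshev polynomial of degree $\ell:=s^2$ and $p(t):=T_\ell(t/\tau)/T_\ell(1/\tau)$. Chebyshev acceleration of the iteration in Proposition 1 maps $u_0=B^{-1}\omega$ to $F\omega$, where
$$F:=p(B^{-1}V)B^{-1}=B^{-1/2}p(S)B^{-1/2}.$$
We also set
$$\rho:=\exp\big(-\sqrt{\gamma s^3/3}\big)\ge e^{-s^2}.\tag{10}$$

**Proposition 4.** *If $\omega-\beta Bu_*\perp\mathcal Z$ for a scalar $\beta$, then $\|F\omega-\beta u_*\|\le2\rho\|\omega\|/s$.*

*Proof.* Put $x_0=B^{-1/2}\omega$. The assumption says that $x_0=\beta x_*+x_\perp$ with $x_\perp\perp\mathcal S$. In particular, $\|x_\perp\|\le\|x_0\|$. Since $\cosh\sqrt y\le1+y$ for $0\le y\le1$,
$$\max_{[0,\tau]}|p|\le\frac1{T_\ell(1+\gamma/(3s))}\le2e^{-\ell\sqrt{\gamma/(3s)}}=2\rho.$$
As $p(1)=1$, we obtain $\|p(S)x_0-\beta x_*\|\le2\rho\|x_0\|$. It remains to use $\|B^{-1/2}\|\le s^{-1/2}$ twice. ∎

### 4.2 Random starting vectors

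The next lemma is a variant of the random sampling lemma of [7].

**Lemma 5.** *Let $G\in\{-1,1\}^{N\times b}$ have independent uniform entries. With probability at least $1-(121N)^re^{-b/24}$, there is $\omega\in\operatorname{range}(G)\otimes\mathcal Y$ with*
$$\omega-Bu_*\perp\mathcal Z,\qquad\|\omega\|\le6s\sqrt N.$$

*Proof.* Fix a unit vector $v=\sum_ae_a\otimes v_a$ in $\mathcal Z$. For a column $g$ of $G$, the variable $X=\|(g^*\otimes I)v\|^2$ satisfies
$$\mathbb EX=1,\qquad\mathbb EX^2=1+2\sum_{a\ne a'}(\operatorname{Re}v_a^*v_{a'})^2\le3.$$
Hence $\mathbb Ee^{-X/6}\le1-\frac16+\frac3{72}\le e^{-1/8}$. By independence of the columns and Markov's inequality, $\|(G^*\otimes I)v\|^2\le b/2$ has probability at most $e^{b/12-b/8}=e^{-b/24}$.

The unit sphere of $\mathcal Z$ has a $1/(5\sqrt N)$-net with at most $(1+10\sqrt N)^{2r}\le(121N)^r$ points. Since $\|G\|\le\sqrt{Nb}$, it follows that, with the stated probability, all unit vectors $v\in\mathcal Z$ satisfy
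$$\|(G^*\otimes I)v\|\ge\big(\tfrac1{\sqrt2}-\tfrac15\big)\sqrt b\ge\tfrac12\sqrt b.$$
Let $\Pi$ be the orthogonal projector onto $\mathcal Z$. Then $\Pi(G\otimes I)$ maps onto $\mathcal Z$ and has a right inverse of norm at most $2/\sqrt b$. By Lemma 3, there is $y$ with $\Pi(G\otimes I)y=\Pi Bu_*$ and $\|y\|\le6s/\sqrt b$. Take $\omega=(G\otimes I)y$. ∎

### 4.3 Separation of variables

We use the low-rank form of the ADI iteration [14]. Put $M=s^6$, and let $\kappa_1,\dots,\kappa_{M^2}$ list each of the numbers $1,2,4,\dots,2^{M-1}$ exactly $M$ times. Define
$$\pi_m(x)=\prod_{k=1}^m\frac{x-\kappa_k}{x+\kappa_k},\qquad f_m(x)=\frac{\pi_{m-1}(x)}{x+\kappa_m}.$$

**Lemma 6.** *For Hermitian $P\succeq2I$ and $P'\succeq0$, the matrix $\widetilde R=\sum_{m=1}^{M^2}2\kappa_mf_m(P)\otimes f_m(P')$ satisfies*
$$\|(P\otimes I+I\otimes P')^{-1}-\widetilde R\|\le2^{-M},\qquad\|\widetilde R\|\le1.$$

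*Proof.* It suffices to consider scalars $x\ge2$ and $y\ge0$. Summing the identity
$$\pi_{m-1}(x)\pi_{m-1}(y)-\pi_m(x)\pi_m(y)=2\kappa_m(x+y)f_m(x)f_m(y)$$
shows that the error is $\pi_{M^2}(x)\pi_{M^2}(y)/(x+y)$. Every factor of $\pi_{M^2}$ has modulus at most one on $[0,\infty)$, which settles the case $x\ge2^M$. Otherwise, $M$ of the shifts satisfy $\kappa\le x<2\kappa$, so that $|\pi_{M^2}(x)|\le3^{-M}$. The second bound follows from the first. ∎

Set $\eta=2^{-s^3}$. For $1\le j\le s$ and $z_1,\dots,z_{j-1}\in\{0,\eta,\dots,\ell\eta\}$, consider
$$P=A_L+sI+\sum_{k=1}^{j-1}z_kh_k\quad\text{on }\mathcal X_0\otimes\dots\otimes\mathcal X_{j-1},\tag{11}$$
and form all products
$$f_{m_0}(P)\,E_{j\alpha_1}\,f_{m_1}(P)\cdots E_{j\alpha_q}\,f_{m_q}(P),\qquad0\le q\le s.\tag{12}$$
In the standard basis of $\mathcal X_1\otimes\dots\otimes\mathcal X_{j-1}$, each product has the form $\sum_{a,a'}L_{aa'}\otimes e_ae_{a'}^*$ with $N\times N$ blocks $L_{aa'}$. Let $\mathcal L$ be the list of all blocks obtained in this way. Counting the choices gives
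$$|\mathcal L|\le s\,(s^2+1)^{s-1}(s+1)\,s^{12(s+1)}d^{2s}d^{2(s-1)}\le(ds)^{20s}.\tag{13}$$
This bound does not involve $N$, and the list itself is independent of $A_R$, $\lambda$ and $u_*$.

**Proposition 7.** *There is an absolute constant $s_0\ge 3$ such that, for $s\ge s_0$, some matrix of the form $\widetilde F=\sum_{L\in\mathcal L}L\otimes Y_L$ satisfies $\|F-\widetilde F\|\le\rho/s$.*

*Proof.* Let $\mathcal M$ be the linear space of all matrices of this form. With $h_0:=I$, define
$$R(z)=\Big(B+\sum_{k=0}^sz_kh_k\Big)^{-1}.$$
For $z\ge0$ we have $\|R(z)\|\le1$. Since $\partial_kR=-Rh_kR$, it follows that $\|\partial^\nu R(z)\|\le|\nu|!$ for every multi-index $\nu$.

We first express $F$ through derivatives of $R$. The vector $\zeta=(-s-\lambda,1,\dots,1)$ satisfies $\|\zeta\|_1\le4s$ and $R(t\zeta)=(B-tV)^{-1}$ for small $t$. Therefore
$$(B^{-1}V)^aB^{-1}=\frac1{a!}(\zeta\cdot\partial)^aR(0).$$
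By the three-term recurrence, the coefficients of $T_\ell$ have absolute sum at most $3^\ell$. Since $1\le1/\tau\le4/3$, those of $p$ have absolute sum at most $4^\ell$. Hence
$$F=\sum_{|\nu|\le\ell}c_\nu\,\partial^\nu R(0),\qquad\sum_\nu|c_\nu|\le(16s)^\ell.\tag{14}$$

Fix $\nu$ with $|\nu|\le\ell=s^2$. There is an index $j\in\{1,\dots,s\}$ with $q:=\nu_j\le s$. Let $\nu'$ be $\nu$ with this entry set to zero. Then $\partial^\nu R=\partial^{\nu'}\Phi$, where
$$\Phi:=\partial_j^qR=(-1)^qq!\,(Rh_j)^qR.$$
Consider the forward difference quotient of $\Phi$ at $0$ of order $\nu'$ and step $\eta$. It is an average of $\partial^\nu R(z)$ over points $z\ge0$ with $\|z\|_1\le\ell\eta$, so it differs from $\partial^\nu R(0)$ by at most $\ell\eta(\ell+1)!$. It is also a linear combination of values $\Phi(z)$ with $z\in\{0,\eta,\dots,\ell\eta\}^{s+1}$ and $z_j=0$, whose coefficients have absolute sum at most $(2/\eta)^\ell$.

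At such a point the bond $h_j$ is absent from $R(z)^{-1}$. Thus $R(z)^{-1}=P\otimes I+I\otimes P'$, with $P$ from (11) and
$$P'=A_R+z_0I+\sum_{k>j}z_kh_k\succeq0.$$
Replacing each of the $q+1$ factors $R(z)$ by the matrix $\widetilde R$ of Lemma 6 changes $\Phi(z)$ by at most $(s+1)!\,2^{-M}$. After expanding $\widetilde R$ and $h_j$, the result is a sum of Kronecker products with left factors (12), and so it belongs to $\mathcal M$.

Together with (14), this shows that
$$\operatorname{dist}(F,\mathcal M)\le(16s)^\ell\Big(\ell(\ell+1)!\,2^{-s^3}+(s+1)!\,2^{s^5+s^2-s^6}\Big)\le2^{-s^3+O(s^2\log s)}.$$
For $s\ge s_0$, the right-hand side is at most $e^{-s^2}/s\le\rho/s$. ∎

### 4.4 Accuracy and cost of the sweep

We can now complete the algorithm. Given $r$ and $s$, it performs the following steps for $i=1,\dots,n-1$.

1. Shift $K_i$ to obtain $A_L$ with $0\le\lambda_1(A_L)\le1$, and form $\mathcal L$.
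2. Draw a new random sign matrix $G$ with $N$ rows and $b=48rs^2$ columns.
3. Use a QR decomposition to compute $Q_i$ with $\min\{N,b|\mathcal L|\}$ orthonormal columns whose span contains the columns of all $LG$, $L\in\mathcal L$.
4. Compute $K_{i+1}$ from (5).

Finally, it approximately diagonalizes $K_n$ and returns the corresponding MPS $v_1,v_2,\dots$ in order of increasing Rayleigh quotient.

**Theorem 8.** *Let $r\ge1$, $w\ge0$, $0<\Delta\le1$ and $0<\varepsilon\le\Delta/2$. Suppose that the chain (1) and the index $k$ satisfy*
$$\lambda_k\le\min\{\lambda_{r+1}-\Delta,\ \lambda_1+w\}.$$
*With a sufficiently large absolute constant $C$, set*
$$s=\Big\lceil C\Big(w+\Delta^{-1}\log^2\frac{2d}\Delta+\Delta^{-1/3}\log^{2/3}\frac{nr}\varepsilon\Big)\Big\rceil.\tag{15}$$
*Then the algorithm takes $nr^3(ds)^{O(s)}$ operations and returns orthonormal MPS of bond dimension at most $r(ds)^{22s}$. With probability at least $1-\varepsilon$, there are at least $k$ of them and*
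$$|v_j^*Hv_j-\lambda_j|\le\varepsilon,\qquad j=1,\dots,k.$$

*Proof.* Note that $k\le r$. By (13), $D_i\le48rs^2(ds)^{20s}\le r(ds)^{22s}$, so that $N\le r(ds)^{23s}$ at every site. Take $\gamma=\Delta/2$. The second term in (15) gives $\sqrt{\Delta s}\ge C'\log(ds)$ and the third gives $\sqrt{\Delta s^3}\ge C'\log(nr/\varepsilon)$, where $C'\to\infty$ as $C\to\infty$. For large $C$, we therefore have $s\ge\max\{s_0,w+2\}$ and
$$N\rho\le\frac{\varepsilon}{200\,n^2r}.\tag{16}$$
By (10), this implies $121N\le e^{s^2}$. The failure probability in Lemma 5 is thus at most $e^{-rs^2}\le\rho\le\varepsilon/(nr)$.

We show by induction that, unless one of the applications of Lemma 5 below fails,
$$\lambda_j(H^{(i)})\le\lambda_j+(i-1)\frac\varepsilon{2n},\qquad j=1,\dots,k.\tag{17}$$
This is clear for $i=1$. Assume it for some $i<n$, condition on the previous random choices, and fix orthonormal eigenvectors $u_1,\dots,u_k$ for the $k$ smallest eigenvalues of $H^{(i)}$. By interlacing, $\lambda_j(H^{(i)})\ge\lambda_j$ for all $j$. Together with (17), this gives
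$$\lambda_k(H^{(i)})+\gamma\le\lambda_{r+1}(H^{(i)}),\qquad\lambda_k(H^{(i)})\le\lambda_1(H^{(i)})+w+1.$$
Hence (7) holds for each choice $u_*=u_j$.

Take $\omega$ from Lemma 5 and $\widetilde F$ from Proposition 7. By Step 3, $\widetilde F\omega\in\operatorname{range}(Q_i)\otimes\mathcal Y$. With $\Pi=Q_iQ_i^*\otimes I$, Propositions 4 and 7 yield
$$\|(I-\Pi)u_j\|\le\|\widetilde F\omega-u_j\|\le3\rho\|\omega\|/s\le18\sqrt N\rho.$$
By (16), every unit vector $u\in\operatorname{span}\{u_1,\dots,u_j\}$ then satisfies
$$\|(I-\Pi)u\|\le18\sqrt{rN}\rho\le\frac\varepsilon{4n^2}<1.$$
In particular, $\Pi$ is injective on this span. For $v=\Pi u/\|\Pi u\|$, the trace norm of $uu^*-vv^*$ equals $2\|(I-\Pi)u\|$. Since $\|H^{(i)}\|\le n$, we obtain
$$v^*H^{(i)}v\le\lambda_j(H^{(i)})+\frac\varepsilon{2n}.$$
The Courant–Fischer theorem now gives (17) for $i+1$. Lemma 5 is used fewer than $nr$ times. With probability at least $1-\varepsilon$, we thus have $\lambda_j\le\lambda_j(K_n)\le\lambda_j+\varepsilon/2$ for $j\le k$.

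The classical Jacobi method [15, Sec. 8.5], with the pivots kept in a heap, reduces the off-diagonal part of $K_n$ to norm $\varepsilon/2$ in $O(N^3\log^2(nN/\varepsilon))$ operations. By Weyl's inequality, the sorted diagonal entries are then within $\varepsilon/2$ of the eigenvalues of $K_n$. This proves the error bound.

It remains to count the work per site. The shift in Step 1 is found by bisection with $O(\log n)$ Cholesky factorizations. All other steps consist of $(ds)^{O(s)}$ products, inversions and QR decompositions of matrices whose dimensions are at most $r(ds)^{O(s)}$. Finally, $\log(nN/\varepsilon)\le s^2$ by (10) and (16), so all logarithmic factors are absorbed. ∎

The first consequence is the bound (3).

**Corollary 9.** *Let $\lambda_2-\lambda_1\ge\Delta$ and $0<\varepsilon\le1/2$. With probability at least $1-\varepsilon$, an MPS $v$ of bond dimension $(ds)^{O(s)}$ with $\sin\angle(v,u_*)\le\varepsilon$ is computed in $n(ds)^{O(s)}$ operations, where*
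$$s=O\big(\Delta^{-1}\log^2(2d/\Delta)+\Delta^{-1/3}\log^{2/3}(n/\varepsilon)\big).$$
*For fixed $d$ and $\Delta$, the cost is $n\,(n/\varepsilon)^{o(1)}$.*

*Proof.* Apply Theorem 8 with $r=k=1$, $w=0$ and tolerance $\Delta\varepsilon^2$, and use $\Delta\sin^2\angle(v,u_*)\le v^*Hv-\lambda_1$. ∎

The second consequence needs no gap between consecutive eigenvalues.

**Corollary 10.** *Fix $d$, $w$ and $\Delta$, and suppose that $H$ has at most $r=n^{O(1)}$ eigenvalues below $\lambda_1+w+\Delta$. For $\varepsilon=n^{-O(1)}$, all eigenvalues up to $\lambda_1+w$ are approximated within $\varepsilon$ by the Rayleigh quotients of orthonormal MPS, with probability at least $1-\varepsilon$, in $r^3n^{1+o(1)}$ operations.*

*Proof.* Theorem 8 applies with $s=O(\log^{2/3}n)$. ∎

For a single cut, the bootstrapping argument of [3] removes the dependence on $n$.

**Corollary 11.** *Let $\lambda_2-\lambda_1\ge\Delta$, and let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values of any unfolding of the unit ground state. For every integer $s\ge C\Delta^{-1}\log^2(2d/\Delta)$,*
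$$\sum_{j>(ds)^{20s}}\sigma_j^2\le\exp\big(-\sqrt{\Delta s^3}\big).$$

*Proof.* Use (6) with $\mathcal X_0$ the full space to the left of the cut, $r=1$ and $\gamma=\Delta$. Write $J_s=(ds)^{20s}$ and $\rho_s=\rho$. Let $\omega$ be a unit product vector with $u_*^*\omega=\sigma_1$. Since $\mathcal Z=\operatorname{span}\{u_*\}$, Proposition 4 applies with $\beta=\sigma_1/\|u_*\|_B^2\ge\sigma_1/(3s)$. The unfolding of $\widetilde F\omega/\beta$ has rank at most $J_s$, and so
$$1-J_s\sigma_1^2\le\sum_{j>J_s}\sigma_j^2\le81\rho_s^2/\sigma_1^2.$$
For large $C$, we have $324\rho_s^2J_{s+1}\le1$ for all admissible $s$. Then $\sigma_1^2\le1/(2J_s)$ would imply $\sigma_1^2\le162\rho_s^2\le1/(2J_{s+1})$, and by induction $\sigma_1=0$. Hence $\sigma_1^2>1/(2J_s)$. The sum is therefore at most $162J_s\rho_s^2$, which gives the claim for large $C$. ∎

## 5 Bond dimension for a specific chain

In integrable gapped chains, the singular values decay like $\exp(-c\log^2j)$ [16], which would correspond to the exponent $1/2$ in (3). In this section, we show that general gapped chains require $2/3$. Unlike the entropy lower bounds in [17, 18], which concern a closing gap, the result applies at a fixed gap.

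A clock in the style of Feynman and Kitaev [19] creates $k$ entangled pairs to the left of a cut. One member of each pair then moves according to an exclusion process.

### 5.1 Transport in the exclusion process

Consider $k$ particles on $2k$ sites, described by their occupation vector $\xi\in\{0,1\}^{2k}$. Each particle jumps to each vacant neighboring site at rate one. Let $-\Lambda$ be the generator, which is symmetric, and let $\xi^0$ be the configuration that fills the left half. We assume
$$0<g\le1,\qquad\sqrt{gk}\ge2\log(8k/g).\tag{18}$$
The next lemma is a finite-volume lower bound corresponding to the cubic tail of the current found in [20]. Its proof uses Gärtner's exponential transformation [21].

**Lemma 12.** *For $t=\sqrt{k^3/g}$, there is a configuration $\xi$ with at least $k/4$ particles in the right half such that*
$$(e^{-t\Lambda})_{\xi,\xi^0}\ge4^{-k-1}\exp\big(-4\sqrt{gk^3}\big).$$

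*Proof.* Let $\mathbb P$ be the law of the process started at $\xi^0$, up to time $t$. Let $\mathcal E$ be the event that at least $k/4$ particles are in the right half at time $t$. Put $\theta=\sqrt{g/k}$, so that $t=k/\theta$. Let $\mathbb Q$ be the law obtained with rates $e^\theta$ to the right and $e^{-\theta}$ to the left, and let $\mathcal G$ be its generator.

Define $Z_j=\exp(\theta\sum_{i\le j}(2\xi_i-1))$, so that $Z_0=Z_{2k}=1$. Checking the four values of $(\xi_j,\xi_{j+1})$ shows that
$$\mathcal GZ_j=Z_{j-1}+Z_{j+1}-2\cosh(\theta)Z_j,\qquad0<j<2k.$$
Thus $Z=\sum_{j=1}^{2k-1}Z_j$ satisfies $\mathcal GZ\le2-\theta^2Z$. Initially $Z\le2ke^{\theta k}$, so its $\mathbb Q$-expectation at time $t$ is at most $2k+2/\theta^2\le4k/g$. Outside $\mathcal E$, we have $Z\ge Z_k\ge e^{\theta k/2}\ge8k/g$ by (18). Markov's inequality gives $\mathbb Q(\mathcal E)\ge1/2$.

The relative entropy $\operatorname{KL}(\mathbb Q\|\mathbb P)$ is the $\mathbb Q$-expected time integral of $\sum(q\log q-q+1)$, where the sum runs over the possible jumps and $q=e^{\pm\theta}$ is their rate [22, App. 1]. There are fewer than $2k$ terms, each at most $\theta^2$. Hence $\operatorname{KL}(\mathbb Q\|\mathbb P)\le2k\theta^2t=2\sqrt{gk^3}$. The entropy inequality
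$$\mathbb Q(\mathcal E)\log\frac1{\mathbb P(\mathcal E)}\le\operatorname{KL}(\mathbb Q\|\mathbb P)+\log2$$
gives $\mathbb P(\mathcal E)\ge\frac14\exp(-4\sqrt{gk^3})$. Since there are at most $4^k$ configurations, the claim follows. ∎

### 5.2 A gapped chain with slowly decaying singular values

Take $2k+1$ sites with $d=8$. The local basis consists of a *frozen* state $\mathsf f$, a *pointer* $\mathsf p$, and six *melted* states $\mathsf m_{a,c}$. Here $a\in\{0,1\}$ is a record that stays at its site, and $c\in\{0,1,\circ\}$ is a particle of color $0$ or $1$, or a vacancy. Let $\Pi_{\mathsf m}$ project onto the melted states. Set
$$\phi_j=\begin{cases}(\mathsf m_{0,0}+\mathsf m_{1,1})/\sqrt2,&j\le k,\\ \mathsf m_{0,\circ},&j>k,\end{cases}\qquad\chi_j=\mathsf p\otimes\mathsf f-\phi_j\otimes\mathsf p.$$
The Hamiltonian $\widehat H$ has three terms on each pair of sites $j,j+1$:

- the projector onto all pairs of basis states that are not of type $\mathsf{mm}$, $\mathsf{mp}$, $\mathsf{pf}$ or $\mathsf{ff}$;
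- the pointer term $\frac g4\big(\chi_j\chi_j^*+(\Pi_{\mathsf m}-\phi_j\phi_j^*)\otimes\mathsf{pp}^*\big)$;
- the hopping term $I-X$, where $X$ exchanges the entries $c$ of two melted sites if exactly one of them is a vacancy, and fixes all other basis states.

We add $\mathsf{ff}^*+g\Pi_{\mathsf m}$ on the first site and $\Pi_{\mathsf m}$ on the last. All terms are positive semidefinite with nonpositive off-diagonal entries, and $\widehat H/6$ has the form (1).

**Proposition 13.** *Under (18), $\widehat H/6$ has a unique ground state $\psi$ and a gap of at least $g/8$. The unfolding of the unit vector $\psi$ after site $k$ has at least $2^{k/4}$ singular values that are at least*
$$\sigma:=\exp\big(-7\sqrt{gk^3}\big).$$

*Proof.* The only basis states that avoid all penalties of weight one have the pattern $\mathsf m^j\,\mathsf p\,\mathsf f^{2k-j}$ with $0\le j\le2k$. Among them, only $y_0=\mathsf p\,\mathsf f^{2k}$ avoids the penalty $g$. Hence
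$$\widehat H\succeq g(I-y_0y_0^*),\qquad y_0^*\widehat Hy_0=g/4.$$
It follows that $0\le\lambda_1(\widehat H)\le g/4$, $\lambda_2(\widehat H)\ge g$ and $|\psi(y_0)|^2\ge3/4$. This proves the claim on the gap. Because the off-diagonal entries are nonpositive, we may take $\psi\ge0$.

By uniqueness, $\psi$ is supported on the basis states connected to $y_0$ by off-diagonal entries. Pointer moves and hops preserve the following property: the pattern is $\mathsf m^j\,\mathsf p\,\mathsf f^{2k-j}$, the records beyond site $k$ are zero, and the sequence of particle colors equals the sequence of the first $\min\{j,k\}$ records. For $j=2k$, such a state is determined by its records $a\in\{0,1\}^k$ and its occupation vector $\xi$. We write $\psi_a(\xi)$ for its amplitude.

The eigenvalue equation gives $\widehat H_{yy}\psi(y)\ge|\widehat H_{yy'}|\psi(y')$ for distinct basis states $y,y'$. The state $(a,\xi^0)$ is reached from $y_0$ by $2k$ pointer moves. Along this path, $|\widehat H_{yy'}|\ge g/(4\sqrt2)$ and $\widehat H_{yy}\le g+g/2+1\le5/2$. Therefore
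$$\psi_a(\xi^0)\ge\tfrac12(g/15)^{2k}.\tag{19}$$

The rows of the eigenvalue equation with $j=2k$ show that $(\Lambda+2gI)\psi_a\ge0$ entrywise. Since $e^{-t\Lambda}$ has nonnegative entries, $e^{-t(\Lambda+2gI)}\psi_a$ is entrywise nonincreasing in $t$. With $t$ and $\xi$ from Lemma 12, and using (19), we obtain for every $a$ that
$$\psi_a(\xi)\ge e^{-2gt}(e^{-t\Lambda})_{\xi,\xi^0}\,\psi_a(\xi^0)\ge\tfrac18(g/30)^{2k}e^{-6\sqrt{gk^3}}\ge\sigma.$$
For the last step, note that (18) forces $k\ge17$, so that $\log8+2k\log(30/g)\le2k\log(8k/g)\le\sqrt{gk^3}$.

Let $q\ge k/4$ be the number of particles of $\xi$ in the right half. Their colors are the last $q$ entries of $a$. Let these entries vary and set the others to zero. The left and right parts of the resulting states $(a,\xi)$ select $2^q$ distinct rows and columns of the unfolding. The corresponding submatrix is diagonal, because colors and records agree on the support of $\psi$. Its diagonal entries are at least $\sigma$, and interlacing of singular values completes the proof. ∎

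Placing many copies side by side turns this into a bound that grows with $n$, even at constant accuracy.

**Theorem 14.** *Let $0<\Delta\le1/8$, $0<\varepsilon\le1/2$, and*
$$C\Delta^{-1}\log^3(1/\Delta)\le\log(n/\varepsilon)\le n.$$
*There is a chain (1) with $d=8$ and $\lambda_2-\lambda_1\ge\Delta$ such that every MPS $v$ with $\sin\angle(v,u_*)\le\varepsilon$ has bond dimension $D$ with*
$$\log D\ge c\,\Delta^{-1/3}\log^{2/3}(n/\varepsilon).$$

*Proof.* Put $\mu=\log(n/\varepsilon)$, $g=8\Delta$ and $k=\lfloor g^{-1/3}(\mu/28)^{2/3}\rfloor$. Then $\sigma^2\ge e^{-\mu/2}$. For large $C$, the lower bound on $\mu$ makes $k$ at least a large multiple of $g^{-1}\log^2(8/g)$, so that (18) holds. It also gives $2k+1\le\mu/6$.

Place $m=\lfloor n/(2k+1)\rfloor\ge n/\mu$ uncoupled copies of $\widehat H/6$ along the chain, and add $I-\mathsf{ff}^*$ on each remaining site. The gap is at least $\Delta$, and $u_*=\psi^{\otimes m}\otimes\mathsf f\otimes\dots\otimes\mathsf f$.

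Suppose that $v$ has bond dimension $D<2^{k/4}$. For any unit vector $y$ on the sites after the first copy, the unfolding of $(I\otimes y^*)v$ after site $k$ has rank at most $D$. Proposition 13 and the Eckart–Young theorem give $|(\psi\otimes y)^*v|^2\le(1-\sigma^2)\|v\|^2$. Maximizing over $y$ yields
$$\|(\psi^*\otimes I)v\|^2\le(1-\sigma^2)\|v\|^2.$$
The unfoldings of $(\psi^*\otimes I)v$ again have rank at most $D$, so the argument can be repeated for every copy. Since $m\sigma^2\ge\varepsilon e^{\mu/2}/\mu\ge\varepsilon\ge2\varepsilon^2$, we arrive at
$$\cos^2\angle(v,u_*)\le(1-\sigma^2)^m\le\frac1{1+2\varepsilon^2}<1-\varepsilon^2.$$
Accuracy $\varepsilon$ therefore requires $D\ge2^{k/4}$. ∎

Up to constants, the lower restriction on $\log(n/\varepsilon)$ says that the second term dominates in Corollary 9. In the range of Theorem 14, the upper and lower bounds on $\log D$ thus differ by a factor $O(\log\log(n/\varepsilon))$.

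## 6 Conclusions

A single sweep finds the ground state of any gapped chain (1) in almost linear time, and it finds polynomially many low-lying eigenvalues in polynomial time under the density condition of Corollary 10. The bond dimension it produces has the optimal exponent $2/3$. The upper bounds rest on a preconditioner that separates the two ends of the chain while distorting the wanted eigenvector only by a constant.

The factor $\log\log(n/\varepsilon)$ between the bounds on $\log D$ remains open. We have not analyzed rounding errors, and the list $\mathcal L$ is far too long for practical use. It would be of interest to know whether a small, adaptively chosen part of it retains the guarantee.
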